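\documentclass[reqno,12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

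\title[A Sub-Weyl Bound in Half-Integral Weight]{A Sub-Weyl Bound for Half-Integral Weight Coefficients and Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2000 Conrey and Iwaniec bounded the normalized Fourier coefficients of a half-integral weight cusp form at square-free $n$ by $n^{1/6+\epsilon}$. Under the Kohnen-Zagier formula this is the Weyl bound for quadratic twists of modular $L$-functions. We lower the exponent for every $n$ with a divisor $n^{\alpha}$, $1/3<\alpha<8/21$, and for cusp forms of any level. Neither factor of $n$ needs to factor further. When $n$ has only small prime factors the exponent approaches $12/73$. We deduce sub-Weyl bounds for the corresponding quadratic twists of every holomorphic or Maass newform with trivial character. The proof trades the divisor of the index for a factor in the level, and then estimates high moments of short sums of Kloosterman sums.
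\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The formulae of Waldspurger \cite{Wa81} and of Kohnen and Zagier \cite{KZ,Ko} identify squares of Fourier coefficients in half-integral weight with central values of twisted $L$-functions. Williams \cite{Wi} recently proved such a formula in level $1$ for powers of the eta multiplier. A basic question about the numbers in these formulae is how large they can be.

Let $\lambda\geq1$ be an integer, let $4\mid N$, and write $e(z):=e^{2\pi iz}$. Consider a cusp form
\begin{equation}\label{eqn:F}
F(z)=\sum_{m\geq1}a(m)e(mz)\in S_{\lambda+1/2}(\Gamma_0(N),\psi),\qquad b(m):=a(m)m^{1/4-\lambda/2},
\end{equation}
in the sense of Shimura \cite{Sh}. This includes the forms of \cite{Wi}, which have level $576$ after $z$ is replaced by $24z$. The Ramanujan-Petersson conjecture predicts that $b(n)\ll n^{\epsilon}$ for square-free $n$. It corresponds to the Lindel\"of hypothesis for quadratic twists, while the exponent $1/4$ corresponds to convexity. Iwaniec \cite{Iw} obtained the exponent $3/14$, and Duke \cite{Du} extended his method to weight $3/2$ and to Maass forms. Conrey and Iwaniec then reached the Weyl exponent by means of a cubic moment.

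\begin{theorem*}\cite{CI}
If $F\in S_{\lambda+1/2}(\Gamma_0(4))$ with $\lambda\geq6$, then $b(n)\ll_{F,\epsilon}n^{1/6+\epsilon}$ for square-free $n$.
\end{theorem*}

For other levels see \cite{PY,Ne}. In this paper we go below the exponent $1/6$ whenever $n$ has one divisor of a suitable size. For $1/3<\alpha<8/21$ define
\begin{equation}\label{eqn:delta}
\delta_k(\alpha):=\min\left\{\frac{(k-2)(3\alpha-1)}{6(k+1)},\ \frac{1-(2k+1)(3\alpha-1)}{12(2k-1)}\right\},\qquad
\delta(\alpha):=\max_{k\in\Z_{\geq3}}\delta_k(\alpha).
\end{equation}
Taking $k=3$ shows that $\delta(\alpha)>0$ on the whole interval. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $F$ be as in \eqref{eqn:F}. Suppose that $n=qu>1$, where $q$ is square-free, $(q,uN)=1$, and $q=n^{\alpha}$ with $1/3<\alpha<8/21$. Then
\[
|b(n)|^2\ll_{F,\epsilon}n^{1/3-\delta(\alpha)+\epsilon}.
\]
\end{theorem}

Both $q$ and $u$ are allowed to be prime. At the other extreme, integers without large prime factors always have a suitable divisor.

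\begin{corollary}\label{cor:smooth}
Let $0<\eta<1/21$. There is a number $\vartheta(\eta)<1/6$ such that $b(n)\ll_{F,\eta,\epsilon}n^{\vartheta(\eta)+\epsilon}$ for every square-free $n$ whose prime factors are at most $n^\eta$. If $\eta\leq1/50$ one may take $\vartheta(\eta)=12/73+\eta/10$.
\end{corollary}

Our second result concerns central values. We normalize $L$-functions so that the center is $1/2$, and we write $\chi_D:=\leg{D}{\cdot}$.

\begin{theorem}\label{thm:central}
Let $g$ be a holomorphic or Maass cuspidal newform of any level with trivial character, and let $t\in\R$. If the fundamental discriminant $D$ has a divisor $|D|^\alpha$ with $1/3<\alpha<8/21$, then
\[
L(g\otimes\chi_D,\tfrac12)\ll_{g,\epsilon}|D|^{1/3-\delta(\alpha)+\epsilon}
\qquad\text{and}\qquad
|L(\chi_D,\tfrac12+it)|^2\ll_{t,\epsilon}|D|^{1/3-\delta(\alpha)+\epsilon}.
\]
\end{theorem}

For Dirichlet $L$-functions, Heath-Brown \cite{HB} used a divisor near the cube root of the modulus to reach the Weyl exponent. Smaller exponents were found by Mili\'cevi\'c \cite{Mi} for high prime powers, and by Irving \cite{Ir} and Wu and Xi \cite{WX} for smooth moduli. In degree two, Blomer and Mili\'cevi\'c \cite{BMi} proved the Weyl bound for twists of high prime power conductor, and Holowinsky, Munshi, Sharma, and Streipel \cite{HMSS} obtained a sub-Weyl bound in the $t$-aspect. We know of no earlier sub-Weyl bound for the twists of a general fixed cusp form by characters of square-free conductor. The divisor is essential to our argument, and we obtain no improvement when $n$ or $|D|$ is prime.

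The saving comes from our last result. For $q\geq1$ put
\[
\Kl(a;q):=q^{-1/2}\sum_{\substack{d\bmod q\\ (d,q)=1}}e\left(\frac{a\overline d+d}{q}\right),
\]
where a bar over an integer denotes its inverse for the relevant modulus.

\begin{theorem}\label{thm:moment}
Let $q$ be odd and square-free, let $(a,q)=1$, let $k\geq2$ be an integer, and let $H,Y\geq1$. Suppose that $|z_h|\leq1$, and that $z_h=0$ when $(h,q)>1$. Then
\[
\sum_{\substack{c\leq Y\\(c,q)=1}}\sup_{\theta\in\R}\Big|\sum_{h\leq H}z_h\Kl(ah^2\overline c^{\,2};q)e(h\theta)\Big|^{2k}
\ll_{k,\epsilon}q^{\epsilon}\Big(YH^{k+1}+\big(q^{1/2}+Yq^{-1/2}\big)H^{2k}\Big).
\]
\end{theorem}

\subsection{Outline of the Paper}
Section \ref{sec:numerical} lists some values of the exponent. In Section \ref{sec:background} we set up the forms to which our method applies, and show that the operator $U_q$ is an isometry in half-integral weight. Thus $b(qu)$ can be treated, with no loss in norm, as the $u$th coefficient of a form of level $Nq$.

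In Section \ref{sec:poincare} we bound this coefficient using Poincar\'e series. We include an amplifier built from the indices $u\ell^2$ with $\ell$ prime. In Section \ref{sec:repn} we factor the resulting Kloosterman sums. The part modulo $q$ is a classical Kloosterman sum. The rest is a short combination of linear phases in the product $h$ of two amplifying primes.

We make no attempt to control the frequencies of these phases. Since $h$ is small, Theorem \ref{thm:moment} lets us take the supremum over all frequencies at little cost. We prove it in Section \ref{sec:moments}, and then deduce the other results.

Passing to a higher level and evaluating Sali\'e sums are both ideas of Iwaniec \cite{Iw}, whose auxiliary level is coprime to the index. Amplification is due to Duke, Friedlander, and Iwaniec \cite{DFI}. High moments of short sums are familiar from Burgess's method \cite{Bu}. For the complete sums we rely on Deligne and Katz, in the form given by Fouvry, Kowalski, and Michel \cite{FKM}.

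\section{Numerical Illustrations}\label{sec:numerical}

The table gives four values of \eqref{eqn:delta}, together with the resulting exponent for $|b(n)|^2$ and for $L(g\otimes\chi_D,1/2)$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c||c|c||c|}
\hline
\alpha&k&\delta(\alpha)&1/3-\delta(\alpha)\\
\hline\hline
17/50&10&2/825&91/275\\ \hline
26/73&4&1/219&24/73\\ \hline
7/19&3&1/228&25/76\\ \hline
19/50&3&1/3000&333/1000\\ \hline
\end{array}
\]
For example, let $E/\Q$ be an elliptic curve, and let $|D|=p_1p_2$ with primes $p_1\asymp|D|^{26/73}$ and $p_2$. Then the twist of $E$ by $D$ has central value $O_{E,\epsilon}(|D|^{24/73+\epsilon})$.

\section{Background on Automorphic Forms and Exponential Sums}\label{sec:background}

The value of $\epsilon>0$ may change from line to line. Implied constants may depend on $\epsilon$, on $k$, and on the fixed form. We write $\sigma_0$ for the divisor function, and $\ell$ always denotes a prime.

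\subsection{Forms of Half-Integral Weight}
For odd $d$, let $\varepsilon_d$ be $1$ or $i$ according as $d\equiv1$ or $3\pmod4$. Let $\kappa\in\frac12+\Z$, let $4\mid N$, and let $\psi$ be an even character modulo $N$. Denote by $\cA_\kappa(N,\psi)$ the space of measurable functions on the upper half-plane $\HH$ with
\[
f(\gamma z)=\psi(d)\leg cd\varepsilon_d^{-2\kappa}\left(\frac{cz+d}{|cz+d|}\right)^{\kappa}f(z)\qquad\text{for }\gamma=\smat**cd\in\Gamma_0(N).
\]
The conventions for the symbol and the power are those of \cite{Sh}. Write $z=x+iy$ and $d\mu=y^{-2}dx\,dy$, and set
\[
\widehat f(m,y):=\int_0^1f(x+iy)e(-mx)\,dx,\qquad \hgt(z):=\max_{\gamma\in\SL_2(\Z)}\Im(\gamma z)\leq\max(y,1/y).
\]
If $\Phi$ is invariant under a subgroup $\Gamma$ of finite index in $\SL_2(\Z)$, let $\mathcal M(\Phi)$ be its mean value on $\Gamma\backslash\HH$ with respect to $\mu$. This is independent of $\Gamma$, and is unchanged when $\Phi$ is composed with an element of $\GL_2^+(\Q)$. Put $\|f\|^2:=\mathcal M(|f|^2)$.

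\begin{definition}
A continuous $f\in\cA_\kappa(N,\psi)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $f(z)\ll\hgt(z)^{1/2}\log(2+\hgt(z))$.
\item There are numbers $b(m)$ and continuous functions $W_\pm$, not identically zero, with $\widehat f(m,y)=b(m)|m|^{-1/2}W_{\sgn m}(|m|y)$ for $m\neq0$.
\item There are numbers $\xi(\ell)\ll\ell^{1/2}$ with
\[
|b(m\ell^2)-\xi(\ell)b(m)|\leq\ell^{-1/2}|b(m)|\qquad(\ell\nmid Nm),
\]
and $\sum_{L<\ell\leq2L}|\xi(\ell)|\gg L^{1-\epsilon}$ for all large $L$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:admissible}
Let $f$ be a Maass cusp form of weight $\kappa$, or let $f=y^{\kappa/2}F$ with $F$ as in \eqref{eqn:F} and $\kappa=\lambda+1/2$. If $f$ is an eigenform of $T_{\ell^2}$ for all $\ell\nmid N$ and has a cuspidal Shimura lift, then $f$ is admissible. In the holomorphic case $b(m)$ is given by \eqref{eqn:F} for $m>0$.
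\end{lemma}

\begin{proof}
The function $f$ is bounded, and (2) is its Whittaker expansion. Let $\xi(\ell)$ be the normalized Hecke eigenvalue of the lift, so that $\xi(\ell)\ll\ell^{1/2}$. The formula for $T_{\ell^2}$ gives the displayed inequality in (3). The prime number theorem for the Rankin-Selberg square of the lift gives $\sum_{L<\ell\leq2L}|\xi(\ell)|^2\gg L/\log L$. The Rankin-Selberg bound for its adjoint lift \cite{GJ} gives $\sum_{L<\ell\leq2L}|\xi(\ell)|^4\ll L^{1+\epsilon}$. H\"older's inequality now gives the lower bound in (3).
\end{proof}

We use two known links with $L$-values. The first is the general form of the Kohnen-Zagier formula.

\begin{theorem*}\cite{Wa81,Wa91}, \cite[Thm. 4.3]{BM}
Let $g$ be a cuspidal newform of level $M$ with trivial character. Divide the fundamental discriminants into finitely many classes according to their images in $\prod_{v\mid2M\infty}\Q_v^\times/\Q_v^{\times2}$. Consider a class on which $L(g\otimes\chi_D,1/2)$ is not identically zero. Then there is a form $f$ as in Lemma \ref{lem:admissible}, of some level and character, such that
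\begin{equation}\label{eqn:waldspurger}
|b(|D|)|^2\asymp L(g\otimes\chi_D,\tfrac12)
\end{equation}
for all $D$ in the class.
\end{theorem*}

This is the classical reading of the adelic statement. The form $f$ is a pure tensor in the member of the Waldspurger packet determined by the class, and it is spherical at the primes $p\nmid2M$. At $p\mid2M$ it is an eigenvector for the integral upper triangular matrices with nonzero Whittaker value. Explicit cases are \cite[Cor. 1]{Ko} in odd square-free level and \cite[Thm. 1.1]{Wi} in level $6$.

The second link is the completed Eisenstein series $E^*_{1/2}(z,s)$ of weight $1/2$ in the plus space of level $4$. Its expansion is recorded in \cite[\S5]{DIT}. For fixed $s=1/2+it$ it satisfies (1) and (2), and we have
\begin{equation}\label{eqn:eisenstein}
|b(D)|\asymp_t|L(\chi_D,\tfrac12+it)|,\qquad b(m\ell^2)=\left(\ell^{it}+\ell^{-it}-\leg m\ell\ell^{-1/2}\right)b(m)
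\end{equation}
for fundamental $D$ and $\ell\nmid2m$. By the prime number theorem it is admissible.

\subsection{The Operator \texorpdfstring{$U_q$}{Uq}}
Define
\[
U_qf(z):=q^{-1/2}\sum_{j\bmod q}f\left(\frac{z+j}{q}\right),\qquad\text{so that}\qquad\widehat{U_qf}(m,y)=q^{1/2}\widehat f(qm,y/q).
\]

\begin{lemma}\label{lem:isometry}
Let $q$ be square-free with $(q,N)=1$, and let $f\in\cA_\kappa(N,\psi)$ be bounded. Then $U_qf\in\cA_\kappa\left(Nq,\psi\leg{4q}{\cdot}\right)$ and $\|U_qf\|=\|f\|$.
\end{lemma}

\begin{proof}
The transformation law is \cite[Prop. 1.5]{Sh}, whose proof does not use holomorphy. By induction we may assume that $q=p$ is prime. Expanding the square gives
\[
\|U_pf\|^2=\sum_{j\bmod p}\beta(j),\qquad\beta(j):=\mathcal M\left(f(z+j/p)\overline{f(z)}\right).
\]
Suppose that $p\nmid j$. Choose $v<0$ with $N\mid v$ and $v\equiv1-\overline j\pmod p$, and put
\[
\gamma:=\begin{pmatrix}1&0\\pv&1\end{pmatrix},\qquad
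\gamma':=\begin{pmatrix}1+jv&(j-1-jv)/p\\pv&1-v\end{pmatrix}.
\]
Both matrices lie in $\Gamma_0(N)$, and $\gamma z+j/p=\gamma'(z+1/p)$. The factor $cz+d$ for $\gamma$ at $z$ equals the corresponding factor for $\gamma'$ at $z+1/p$. The multiplier of $\gamma$ is $1$. Since $1-v$ is positive and congruent to $1$ modulo $N$, the multiplier of $\gamma'$ is
\[
\leg{pv}{1-v}=\leg{p}{1-v}=\leg{1-v}{p}=\leg jp.
\]
Therefore
\[
f(\gamma z+j/p)\overline{f(\gamma z)}=\leg jpf(z+1/p)\overline{f(z)},
\]
and so $\beta(j)=\leg jp\beta(1)$. These terms sum to zero, which leaves $\beta(0)=\|f\|^2$.
\end{proof}

\subsection{Exponential Sums}
For square-free $q$ we have
\begin{equation}\label{eqn:weil}
\Kl(a;q)=\prod_{p\mid q}\Kl\big(a\,\overline{(q/p)}^{\,2};p\big)\in\R,\qquad|\Kl(a;q)|\leq\sigma_0(q).
\end{equation}
For odd $c$ define the Sali\'e sum $T(m,m';c):=\sum_{d\bmod c}\leg dce\big((m\overline d+m'd)/c\big)$. It satisfies
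\begin{equation}\label{eqn:salie-bound}
|T(m,m';c)|\leq\sigma_0(c)(m,m',c)^{1/2}c^{1/2}.
\end{equation}
If $(m',c)=1$, then \cite[\S12.3]{IK}
\begin{equation}\label{eqn:salie}
T(m,m';c)=\varepsilon_c\leg{m'}{c}c^{1/2}\sum_{\substack{v\bmod c\\v^2\equiv mm'}}e\left(\frac{2v}{c}\right).
\end{equation}

\begin{lemma}\label{lem:products}
Let $p$ be an odd prime, and let $a_1,\dots,a_{2k}\in\F_p^\times$ with $a_i\neq a_1$ for $i\geq2$. Then for every $v\in\F_p$ we have
\[
\sum_{x\in\F_p^\times}e\left(\frac{vx}{p}\right)\prod_{i=1}^{2k}\Kl(a_i\overline x^{\,2};p)\ll_kp^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal K_a$ be the lisse sheaf on $\mathbb G_m$, of rank two and weight zero, with trace function $-\Kl(ax;p)$. As $a$ runs over distinct values, the joint geometric monodromy group of these sheaves is the full product of copies of $\SL_2$. This is due to Katz; see \cite[Ex. 2.3(1) and Lemma 2.4]{FKM}. The group is connected, so it is unchanged under pullback by the finite \'etale map $x\mapsto x^{-2}$.

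The copy of $\SL_2$ attached to $a_1$ acts on $\bigotimes_i\mathcal K_{a_i}$ as a multiple of the standard representation. Hence the pullback of this tensor product has no geometric quotient of rank one. Its twist by an Artin-Schreier sheaf therefore has vanishing $H^2_c$. All conductors are bounded in terms of $k$, so the estimate follows from Deligne's theorem \cite[Prop. 1.1]{FKM}.
\end{proof}

\section{Poincar\'e Series in Level \texorpdfstring{$Nq$}{Nq}}\label{sec:poincare}

We fix the following notation for this section and the next. Let $f\in\cA_\kappa(N,\psi)$ be admissible. Let $n=qu$ be a nonzero integer of sign $\pm$, with $q\geq1$ square-free and $(q,uN)=1$. Let $1\leq L\leq|n|$. Let $\cL$ be a set of primes in $(L,2L]$ which do not divide $Nn$ and which lie in a single class modulo $N$.

Choose a smooth function $w$, supported in an interval $[1/A,A]$, with
\[
\int_0^\infty W_\pm(y)\overline{w(y)}\,\frac{dy}{y^2}=1.
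\]
Both $w$ and $A$ depend only on $f$ and the sign of $n$. For $c>0$ with $Nq\mid c$, the Kloosterman sum attached to the multiplier of $U_qf$ is
\begin{equation}\label{eqn:K}
K(m,m';c):=\sum_{\substack{d\bmod c\\(d,c)=1}}\overline{\psi(d)}\,\varepsilon_d^{2\kappa}\leg{qc}{d}e\left(\frac{m\overline d+m'd}{c}\right).
\end{equation}

\begin{proposition}\label{prop:poincare}
For $\ell\in\cL$ let $|x_\ell|\leq1$, and put $y_\ell:=x_\ell L/\ell$. Define
\[
S(c):=\sup_{\theta\in\R}\Big|\sum_{\ell_1,\ell_2\in\cL}\overline{y_{\ell_1}}\,y_{\ell_2}K(u\ell_1^2,u\ell_2^2;c)e(\ell_1\ell_2\theta)\Big|.
\]
Then
\[
\Big|\sum_{\ell\in\cL}x_\ell b(n\ell^2)\Big|^2\ll|n|^\epsilon q\Big(L+\sum_{\substack{c\leq4A|u|L^2\\Nq\mid c}}\frac{S(c)}{c}\Big).
\]
\end{proposition}

\begin{proof}
Let $f_0$ agree with $f$ where $\hgt(z)\leq4A|n|L^2$ and vanish elsewhere, and put $G:=U_qf_0$. Condition (1) gives $\|f_0\|\ll|n|^\epsilon$. Write $\mathfrak F:=\Gamma_0(Nq)\backslash\HH$. Lemma \ref{lem:isometry} gives
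\begin{equation}\label{eqn:norm}
\int_{\mathfrak F}|G|^2d\mu\ll|n|^\epsilon q.
\end{equation}

Let $\nu$ be the multiplier of $G$, and let $\Gamma_\infty$ be the stabilizer of $i\infty$. For $m$ of the same sign as $n$, define
\[
P_m(z):=\sum_{\gamma=\smat**cd\in\Gamma_\infty\backslash\Gamma_0(Nq)}\overline{\nu(\gamma)}\left(\frac{cz+d}{|cz+d|}\right)^{-\kappa}w(|m|\Im\gamma z)\,e(m\Re\gamma z).
\]
The sum is locally finite and has compact support in $\mathfrak F$. If $m=u\ell^2$ with $\ell\in\cL$ and $w(|m|y)\neq0$, then $f_0=f$ on the horizontal line of imaginary part $y/q$. Unfolding therefore gives
\[
\int_{\mathfrak F}G\overline{P_m}\,d\mu=\int_0^\infty q^{1/2}\widehat f(qm,y/q)\overline{w(|m|y)}\,\frac{dy}{y^2}=|m|^{1/2}b(n\ell^2).
\]
Put $P:=\sum_{\ell\in\cL}\overline{x_\ell}\,|u\ell^2|^{-1/2}P_{u\ell^2}$. By the Cauchy-Schwarz inequality and \eqref{eqn:norm},
\begin{equation}\label{eqn:cs}
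\Big|\sum_{\ell\in\cL}x_\ell b(n\ell^2)\Big|^2\ll|n|^\epsilon q\int_{\mathfrak F}|P|^2d\mu.
\end{equation}

To compute the last integral, unfold $P_{m'}$ and sort the terms of $P_m$ according to $c$ and $d\bmod c$. The substitution $z\mapsto z/|m'|-d/c$ gives
\begin{equation}\label{eqn:inner}
\int_{\mathfrak F}P_m\overline{P_{m'}}\,d\mu=\mathbf 1_{m=m'}|m|\int_0^\infty|w(y)|^2\frac{dy}{y^2}+\sum_{\substack{c>0\\Nq\mid c}}K(m,m';c)\,I\left(\frac{\sqrt{mm'}}{c}\right),
\end{equation}
where
\[
I(X):=\int_{\HH}\left(\frac{z}{|z|}\right)^{-\kappa}w\left(\frac{X^2y}{|z|^2}\right)\overline{w(y)}\,e\left(\mp x\mp\frac{X^2x}{|z|^2}\right)d\mu.
\]
In the coordinates $z=Xe^{s+i\phi}$ this becomes
\[
I(X)=\int_0^\pi\int_\R e^{-i\kappa\phi}\,w(Xe^{-s}\sin\phi)\,\overline{w(Xe^{s}\sin\phi)}\,e(\mp2X\cos\phi\cosh s)\,\frac{ds\,d\phi}{\sin^2\phi}.
\]

For us $X=|u|\ell_1\ell_2/c\leq X_0:=4|u|L^2/c$. The integrand vanishes outside the region
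\[
|s|\leq\log A,\qquad\sin\phi\geq(AX_0)^{-1},
\]
which does not depend on $\ell_1,\ell_2$. This region is empty if $c>4A|u|L^2$, and it has measure $O(X_0)$ for $ds\,d\phi/\sin^2\phi$.

Fix $(s,\phi)$ and apply Fourier inversion to both factors of $w$. This writes the integrand as an integral of phases $e(\ell_1\ell_2\theta)$ against a measure in $\theta$. The measure is independent of $\ell_1,\ell_2$, and its total variation is at most $\|\widehat w\|_1^2$. Hence the modulus $c$ contributes
\[
\ll\frac{X_0S(c)}{|u|L^2}\ll\frac{S(c)}{c}
\]
to $\int_{\mathfrak F}|P|^2d\mu$. The first term of \eqref{eqn:inner} contributes $O(L)$. The result follows from \eqref{eqn:cs}.
\end{proof}

\section{Representation of the Kloosterman Sums}\label{sec:repn}

Given $c>0$ with $Nq\mid c$, write $c=qc_0c_1$, where every prime factor of $c_0$ divides $Nn$ and $(c_1,Nn)=1$. Then $N\mid c_0$. Put
\[
q_0:=(q,c_0),\qquad q_1:=q/q_0,\qquad r:=q_0c_0,\qquad a:=(u\overline r)^2\bmod q_1.
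\]
None of these depends on $c_1$. We have $c=rq_1c_1$ with pairwise coprime factors, and $(a,q_1)=1$.

\begin{lemma}\label{lem:repn}
There are an integer $J\leq c_0\sigma_0(q)\sigma_0(c_1)$, real numbers $\theta_j$, and complex numbers $\omega_j$ of modulus one with the following property. If
\[
K^\circ(h;c):=\leg{c_0}{h}(q_1c_1)^{1/2}\Kl(ah^2\overline{c_1}^{\,2};q_1)\sum_{j=1}^J\omega_je(h\theta_j),
\]
then
\[
\sum_{\ell_1,\ell_2\in\cL}\big|K(u\ell_1^2,u\ell_2^2;c)-K^\circ(\ell_1\ell_2;c)\big|\ll c^\epsilon c_0(q_1c_1)^{1/2}L.
\]
\end{lemma}

\begin{proof}
Since $qc=q^2c_0c_1$, quadratic reciprocity shows that the weight in \eqref{eqn:K} is $\Psi(d)\leg d{c_1}$, where
\[
\Psi(d):=\overline{\psi(d)}\,\varepsilon_d^{2\kappa}\leg{c_0}{d}(-1)^{(c_1-1)(d-1)/4}.
\]
The function $\Psi$ has period $c_0$, because $4\mid N\mid c_0$. In particular, no character modulo $q_1$ is present. Put $h=\ell_1\ell_2$. The Chinese remainder theorem gives
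\begin{equation}\label{eqn:crt}
K(u\ell_1^2,u\ell_2^2;c)=K_r\cdot q_1^{1/2}\Kl(ah^2\overline{c_1}^{\,2};q_1)\cdot T(\overline{rq_1}u\ell_1^2,\overline{rq_1}u\ell_2^2;c_1),
\end{equation}
where, with $v:=u\,\overline{q_1c_1}\bmod r$,
\[
K_r:=\sum_{\substack{d\bmod r\\(d,r)=1}}\Psi(d)\,e\left(\frac{v(\ell_1^2\overline d+\ell_2^2d)}{r}\right)
=\leg{c_0}{h}\sum_{\substack{d\bmod r\\(d,r)=1}}\Psi(d)\,e\left(\frac{vh(d+\overline d)}{r}\right).
\]
The second expression comes from the substitution $d\mapsto d\ell_1\overline{\ell_2}$, using $\ell_1\equiv\ell_2\pmod N$.

We shorten this sum. Since $r\mid c_0^2$, replacing $d$ by $d(1+jc_0)$ multiplies the summand by $e(jvh(d-\overline d)/q_0)$. We have $(vh,q_0)=1$, so averaging over $j\bmod q_0$ restricts the sum to $d^2\equiv1\pmod{q_0}$. Thus $\leg{c_0}hK_r$ is a sum of at most $c_0\sigma_0(q)$ terms $\omega e(h\theta)$, where $|\omega|=1$ and neither $\omega$ nor $\theta$ depends on $\ell_1,\ell_2$.

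If $(h,c_1)=1$, then by \eqref{eqn:salie} the Sali\'e sum in \eqref{eqn:crt} equals
\[
\varepsilon_{c_1}\leg{rq_1u}{c_1}c_1^{1/2}\sum_{\substack{v'\bmod c_1\\v'^2\equiv1}}e\left(\frac{2\,\overline{rq_1}\,uv'h}{c_1}\right).
\]
This sum has at most $\sigma_0(c_1)$ terms. Multiplying the two expansions defines $K^\circ$, and $K(u\ell_1^2,u\ell_2^2;c)=K^\circ(h;c)$ whenever $(h,c_1)=1$.

It remains to treat the pairs with $(h,c_1)>1$. By \eqref{eqn:weil} we always have $K^\circ(h;c)\ll c^\epsilon c_0(q_1c_1)^{1/2}$. There are $O(c^\epsilon L)$ such pairs with $\ell_1\neq\ell_2$, and for these \eqref{eqn:crt} and \eqref{eqn:salie-bound} give the same bound for $K$. There are $O(c^\epsilon)$ such pairs with $\ell_1=\ell_2$, and for these the bound for $K$ is larger by a factor of at most $2L$.
\end{proof}

Define
\[
z_h:=\frac12\leg{c_0}{h}\sum_{\substack{\ell_1,\ell_2\in\cL\\\ell_1\ell_2=h}}\overline{y_{\ell_1}}\,y_{\ell_2},\qquad
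V(c_0,c_1):=\sup_{\theta\in\R}\Big|\sum_{h\leq4L^2}z_h\Kl(ah^2\overline{c_1}^{\,2};q_1)e(h\theta)\Big|.
\]
The numbers $z_h$ do not depend on $c_1$. They satisfy $|z_h|\leq1$ and vanish unless $(h,q)=1$. Each phase $e(h\theta_j)$ in Lemma \ref{lem:repn} is absorbed by the supremum. Since $c_0(q_1c_1)^{1/2}/c\leq(qc_1)^{-1/2}$, we obtain
\begin{equation}\label{eqn:S}
\frac{S(c)}{c}\ll c^\epsilon\,\frac{L+V(c_0,c_1)}{(qc_1)^{1/2}}.
\end{equation}

\section{Moments of Short Sums}\label{sec:moments}

In this section we prove Theorem \ref{thm:moment} and use it to sum \eqref{eqn:S} over $c$. The proofs of the main results come at the end.

\subsection{The Moment Estimate}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Let $R_c(\theta)$ be the sum over $h$ in the statement. The trigonometric polynomial $R_c^k$ has at most $kH$ frequencies. The Cauchy-Schwarz inequality and Parseval's identity therefore give
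\[
\sup_\theta|R_c(\theta)|^{2k}\leq kH\int_0^1|R_c(\theta)|^{2k}d\theta.
\]
Let $\mathcal H$ be the set of tuples $\mathbf h=(h_1,\dots,h_{2k})$ of integers in $[1,H]$, coprime to $q$, with
\begin{equation}\label{eqn:linear}
h_1+\dots+h_k=h_{k+1}+\dots+h_{2k}.
\end{equation}
The quantity to be estimated is at most
\begin{equation}\label{eqn:expanded}
kH\sum_{\mathbf h\in\mathcal H}|B(\mathbf h)|,\qquad B(\mathbf h):=\sum_{\substack{c\leq Y\\(c,q)=1}}\prod_{i=1}^{2k}\Kl(ah_i^2\overline c^{\,2};q).
\end{equation}

There are $O(H^k)$ tuples in which every value occurs at least twice. For these \eqref{eqn:weil} gives $B(\mathbf h)\ll q^\epsilon Y$, so they contribute $O(q^\epsilon YH^{k+1})$ to \eqref{eqn:expanded}.

In each remaining tuple some value occurs only once, and by symmetry we may assume that it is $h_1$. Put $g_i:=(q,h_1^2-h_i^2)$ for $i\geq2$. Complete the sum $B(\mathbf h)$ modulo $q$, and factor the complete sums using \eqref{eqn:weil}. Lemma \ref{lem:products} applies at each $p\mid q$ with $p\nmid g_2\cdots g_{2k}$. At the other primes the complete sum is $O(p)$. Hence
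\[
B(\mathbf h)\ll q^\epsilon\left(1+\frac Yq\right)q^{1/2}\prod_{i=2}^{2k}g_i^{1/2}.
\]
It now suffices to show that the sum of $\prod_{i\geq2}g_i^{1/2}$ over these tuples is $O(q^\epsilon H^{2k-1})$.

We use $(g_2g_3)^{1/2}\leq g_2+g_3$. The two terms are treated in the same way, so consider $g_2\prod_{i\geq4}g_i^{1/2}$. This does not involve $h_3$, which is determined by the other entries through \eqref{eqn:linear}. Recall that $\sum_{1\leq j\leq2H}(q,j)\leq2H\sigma_0(q)$. For fixed $h_1$ and each $i\geq4$ we get
\[
\sum_{h_i\neq h_1}g_i^{1/2}\leq\sum_{h_i\neq h_1}\big((q,h_1-h_i)+(q,h_1+h_i)\big)\ll q^\epsilon H.
\]
Similarly,
\[
\sum_{h_1\neq h_2}g_2\leq\sum_{h_1\neq h_2}(q,h_1-h_2)(q,h_1+h_2)\ll q^\epsilon H^2.
\]
The total is $O(q^\epsilon H^{2k-3}\cdot H^2)$, as required.
\end{proof}

\subsection{Coefficients and Central Values}

\begin{proposition}\label{prop:amplified}
Let $f\in\cA_\kappa(N,\psi)$ be admissible, and let $n=qu\neq0$ with $q\geq1$ square-free and $(q,uN)=1$. For every integer $k\geq2$ and for $|n|^\epsilon\leq L\leq|n|$ we have
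\begin{equation}\label{eqn:amplified}
|b(n)|^2\ll|n|^\epsilon\left(\frac qL+|u|^{1/2}L^{1/k}+|u|^{1/2}L\,\Delta^{1/(2k)}\right),\qquad\Delta:=\frac{q^{3/2}}{|u|L^2}+q^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $|n|$ is large. Only $O(1)$ primes in $(L,2L]$ divide $Nn$, and they contribute $O(L^{1/2})$ to the sum in condition (3). By the pigeonhole principle there is a set $\cL$ as in Section \ref{sec:poincare} with $\sum_{\ell\in\cL}|\xi(\ell)|\gg L^{1-\epsilon}$. Choose $|x_\ell|=1$ with $x_\ell\xi(\ell)=|\xi(\ell)|$. Then (3) gives
\begin{equation}\label{eqn:lower}
\Big|\sum_{\ell\in\cL}x_\ell b(n\ell^2)\Big|\gg L^{1-\epsilon}|b(n)|.
\end{equation}

Put $C:=4A|u|L^2/q$. The moduli in Proposition \ref{prop:poincare} are $c=qc_0c_1$ with $c_0c_1\leq C$. Fix $c_0$, and let $1\leq Y\leq C/c_0$. Apply H\"older's inequality and Theorem \ref{thm:moment} with modulus $q_1$ and $H=4L^2$. This gives
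\[
\sum_{Y/2<c_1\leq Y}\frac{L+V(c_0,c_1)}{(qc_1)^{1/2}}\ll|n|^\epsilon\left(\frac Yq\right)^{1/2}\left(L^{1+1/k}+L^2\Big(\frac{q_1^{1/2}}{Y}+q_1^{-1/2}\Big)^{1/(2k)}\right).
\]
The right side increases with $Y$. We have $q/c_0\leq q_1\leq q$, so at $Y=C/c_0$ the innermost bracket is $O(c_0\Delta)$. Summing over dyadic $Y$, and using \eqref{eqn:S} and $k\geq2$, we find that
\[
\sum_{\substack{c\leq4A|u|L^2\\Nq\mid c}}\frac{S(c)}{c}\ll|n|^\epsilon\left(\frac Cq\right)^{1/2}\left(L^{1+1/k}+L^2\Delta^{1/(2k)}\right)\sum_{c_0}c_0^{-1/4}.
\]
The last sum is at most $\prod_{p\mid Nn}(1-p^{-1/4})^{-1}\ll|n|^\epsilon$. Since $(qC)^{1/2}\ll|u|^{1/2}L$, Proposition \ref{prop:poincare} yields
\[
\Big|\sum_{\ell\in\cL}x_\ell b(n\ell^2)\Big|^2\ll|n|^\epsilon\left(qL+|u|^{1/2}L^{2+1/k}+|u|^{1/2}L^3\Delta^{1/(2k)}\right).
\]
Comparing with \eqref{eqn:lower} proves \eqref{eqn:amplified}.
\end{proof}

\begin{corollary}\label{cor:admissible}
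In the setting of Proposition \ref{prop:amplified}, suppose that $q\asymp|n|^\alpha$ with $1/3<\alpha<8/21$. Then $|b(n)|^2\ll|n|^{1/3-\delta(\alpha)+\epsilon}$, uniformly in $\alpha$.
\end{corollary}

\begin{proof}
Write $\alpha=1/3+\beta$. Let $k\geq3$ be such that $\delta:=\delta_k(\alpha)$ is positive, and take $L=|n|^{\beta+\delta+\epsilon}$. Since $\delta\leq\beta/2$, we have $\Delta\ll|n|^{-1/6+\beta/2-2\delta}$. Up to $O(\epsilon)$, the exponents of $|n|$ in the three terms of \eqref{eqn:amplified} are at most
\[
\frac13-\delta,\qquad\frac13-\frac\beta2+\frac{\beta+\delta}{k},\qquad\frac13+\frac\beta2+\delta+\frac1{2k}\left(-\frac16+\frac\beta2-2\delta\right).
\]
The second and third are at most $1/3-\delta$ precisely when
\[
\delta\leq\frac{(k-2)\beta}{2(k+1)}\qquad\text{and}\qquad\delta\leq\frac{1-(6k+3)\beta}{12(2k-1)},
\]
respectively. Both inequalities hold by \eqref{eqn:delta}.

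If $\beta<\epsilon$, then $\delta(\alpha)<\epsilon$ and we may use $k=3$. Otherwise the optimal $k$ is at most $1/\epsilon$. So the implied constant does not depend on $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
It suffices to treat each of the finitely many classes of discriminants separately, and we may discard those on which the central value always vanishes. Let $f$ be the form in \eqref{eqn:waldspurger}, of level $N$. It is admissible by Lemma \ref{lem:admissible}. Let $q$ be the largest factor of the given divisor which is coprime to $N$. Since $D$ is fundamental, $q$ is square-free and coprime to $D/q$, and $q\asymp|D|^\alpha$. Corollary \ref{cor:admissible} with $n=|D|$ gives the first bound. The second follows in the same way from \eqref{eqn:eisenstein}, with $n=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operators $T_{\ell^2}$ with $\ell\nmid N$ are normal and commute. We may therefore assume that $F$ is an eigenform, and for $\lambda=1$ that it either lies in the span of the unary theta series or is orthogonal to that span.

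Unary theta series of level $N$ are supported on the integers $tm^2$ with $t\mid N$. Since $q>1$, our $n$ is not of this form, and so their $n$th coefficients vanish. In all other cases the Shimura lift is cuspidal \cite{Sh,Ci}. Then $y^{\lambda/2+1/4}F$ is admissible by Lemma \ref{lem:admissible}, and Corollary \ref{cor:admissible} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Multiply together the prime factors of $n/(n,N)$ one at a time. Each step increases the product by a factor of at most $n^\eta$. So for large $n$ and $1/3<\alpha_0<1/2$, the interval $[n^{\alpha_0-\eta},n^{\alpha_0}]$ contains a divisor $q$ of $n$ which is coprime to $N$.

Since $\eta<1/21$, we can choose $\alpha_0$ with $[\alpha_0-\eta,\alpha_0]\subset(1/3,8/21)$. The function $\delta_3$ has a positive minimum on this interval, so Theorem \ref{thm:main} gives the first assertion. If $\eta\leq1/50$, take $\alpha_0=26/73$. Then $\delta_4(\alpha)\geq1/219-\eta/5$ throughout the interval, and
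\[
\frac12\left(\frac13-\frac1{219}+\frac\eta5\right)=\frac{12}{73}+\frac\eta{10}.\qedhere
\]
\end{proof}

\end{document}
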